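\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem*{MT}{Main Theorem}
\newtheorem*{TA}{Theorem A}
\newtheorem*{TB}{Theorem B}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\br}{\mathbf r}

\begin{document}
\title[Cycles of algebraic circle diffeomorphisms]
{Algebraic circle diffeomorphisms of bounded degree can have arbitrarily many cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct circle diffeomorphisms $A^{-1}\circ B$ with arbitrarily many attracting cycles, where $A$ and $B$ are rational diffeomorphisms of the circle of uniformly bounded degree. This gives a negative answer to Arnold's problem on the cycles of algebraic correspondences.
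\end{abstract}

\maketitle

\section{Introduction}

An algebraic correspondence of a real algebraic curve $X$ is an algebraic curve in $X\times X$. Its discrete invariants are the genera of the two curves and the bidegree. Suppose that the real points of the correspondence form the graph of a diffeomorphism of a circle. Arnold asked whether the number of isolated cycles of this diffeomorphism is bounded in terms of the discrete invariants \cite{Ar2}. The question is a discrete time counterpart of the second part of Hilbert's sixteenth problem. In this paper we show that there is no such bound, even when $X$ is the projective line and the variables in the equation of the correspondence are separated.

Let us first recall what is known. The question goes back to Arnold's study of the diffeomorphisms $x\mapsto x+q(x)$, where $q$ is a trigonometric polynomial \cite{Ar1}. In 1985, Yakobson bounded the number of their cycles in terms of the degree of $q$ \cite{Ya}. The reason is Fatou's principle that an attracting or parabolic cycle attracts a critical point. The same principle gives a bound for rational diffeomorphisms, that is, for bidegree $(1,d)$. It does not apply to a multivalued map, where one critical point has many orbits. In the opposite direction, Kozlovski \cite{Ko} and Shilin \cite{Shn} found an unbounded number of cycles in generic families of smooth circle diffeomorphisms. These are genericity results in spaces of infinite dimension, and they give no information on a fixed algebraic family. For limit cycles of planar polynomial vector fields, a bound depending only on the degree has recently been announced \cite{OA}. Our result is the following.

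\begin{MT}
There is an integer $d$ with the following property. For every $N\ge1$ there exist rational maps $A$ and $B$ of degree at most $d$, each of which restricts to an orientation preserving diffeomorphism of the unit circle $\T$, such that $(A|\T)^{-1}\circ(B|\T)$ has at least $N$ hyperbolic attracting cycles.
\end{MT}

The real locus of the correspondence $A(y)=B(x)$, namely its intersection with $\T\times\T$, is exactly the graph of this diffeomorphism. After composing $B$ with a M\"obius map of the disk close to the identity, we may assume that $A$ and $B$ have no common critical value. The correspondence is then a nonsingular curve of bidegree at most $(d,d)$. We do not compute a value of $d$.

The proof rests on parabolic renormalization. When a parabolic fixed point disappears, the return maps converge to the horn map composed with an arbitrary rotation. This is Lavaurs' theorem \cite{La,Do}; see \cite{NPT} for real saddle-nodes. The idea of iterating this operation is due to Shishikura \cite{Sh}. We apply it to circle homeomorphisms built from cubes and cube roots, and add two ingredients.

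The first is that the singularities can be used more than once. Suppose that all the cubes and cube roots lie on the parabolic orbit and cancel there. Then the horn map is analytic, and all the singularities reappear in the limit as free parameters. So the operation can be repeated indefinitely in a fixed degree.

The second is a choice of these parameters for which the new horn map contains a small copy of the old one. Only the behavior of the old map near one point enters the estimates, so they do not deteriorate under repetition. The graph of the $k$-th horn map thus has $k$ nested pieces. We control their slopes, and make the graph cross a line of slope one many times.

The paper is organized as follows. In \S2 we introduce the maps to be used and state two limit theorems, Theorems A and B. In \S3 we deduce the Main Theorem from them. In \S4 we prove Theorems A and B.

\section{Horn maps and two limit theorems}

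Write $R_a(x)=x+a$ and $P(x)=x^3$. Odd roots of real numbers are real. Products and powers of maps are compositions. We put $\bar f(x)=-f(-x)$ and $\cN f=f''/f'$. A \emph{circle map} is an increasing homeomorphism of $\R$ which commutes with $R_1$. It is \emph{rational of degree $d$} if it is a lift, under $x\mapsto e^{2\pi ix}$, of the restriction to $\T$ of a rational map of degree $d$. Limits of circle maps are uniform limits.

We count cycles in a way which is invariant under renormalization. A circle map $f$ defines an action $(i,j)\mapsto f^iR_j$ of $\Z^2$. The image of a basis of $\Z^2$ is called a \emph{basis for $f$}.

\begin{definition}
Let $\nu(f)\ge0$ be the supremum of the integers $\ell$ for which there are a basis $(g,h)$ for $f$ with $h>\id$, and points $x_0<\dots<x_\ell<h(x_0)$, such that the numbers $g(x_i)-x_i$ are nonzero and alternate in sign.
\end{definition}

\begin{lemma}\label{nu}
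\begin{itemize}
\item[1.] If $f_j\to f$, then $\nu(f)\le\liminf\nu(f_j)$.
\item[2.] $\nu(\bar f)=\nu(f)$.
\item[3.] If $(T,F)$ is a basis for $f$ and $\Theta$ is an increasing homeomorphism of $\R$ with $\Theta T=R_1\Theta$, then $\nu(\Theta F\Theta^{-1})=\nu(f)$.
\end{itemize}
\end{lemma}

\begin{proof}
The conditions in the definition are open. Under reflection they are satisfied by $(\bar g,\bar h^{-1})$ and the points $-x_i$. They depend only on the action, up to conjugacy and automorphisms of $\Z^2$.
\end{proof}

We shall use Fatou coordinates for two kinds of maps.

A \emph{line map} is an increasing homeomorphism $T>\id$ of $\R$ such that $T(x)-x-1$ is holomorphic at infinity and is $O(x^{-2})$. Its Fatou coordinates are
\begin{equation}\label{std}
\Phi_\pm(x)=\lim_{j\to\pm\infty}\big(T^j(x)-j\big),
\end{equation}
up to additive constants.

A circle map $T$ is called \emph{parabolic} if $T(0)=0$, $T$ is an analytic diffeomorphism of $(0,1)$ with $T>\id$ there, and $P^{-1}TP$ is analytic at $0$ with
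$$
P^{-1}TP(w)=w+bw^2+\cdots,\qquad b>0.
$$
In this case $\Phi_-:(0,1)\to\R$ is the repelling Fatou coordinate at $0$, and $\Phi_+:(0,1)\to\R$ is the attracting Fatou coordinate at $1$. They are analytic diffeomorphisms, defined up to additive constants. In the local variable $w$ each extends holomorphically to a sector, where it equals $-1/(bw)+c\log(\mp w)+O(1)$; see \cite{Do,Sh}.

In both cases $\Phi_\pm$ are increasing homeomorphisms onto $\R$, they satisfy $\Phi_\pm T=R_1\Phi_\pm$, and
\begin{equation}\label{aff}
\Phi_\pm(x)-\Phi_\pm(x_0)=\lim_{j\to\pm\infty}\frac{T^j(x)-T^j(x_0)}{T^{j+1}(x_0)-T^j(x_0)}
\end{equation}
locally uniformly. In the parabolic case the quotient may equally be computed in the variable $w$. The circle map $\Phi_+\Phi_-^{-1}$ is called a \emph{horn map} of $T$. It is defined up to composition with translations on both sides.

For odd $m$ set $S_m(\xi)(x)=(x^m+\xi)^{1/m}$. A \emph{dipole} is a map
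$$
D_{p,\eta}=R_p\,S_3(\eta)\,R_{-p}=R_p\,P^{-1}R_\eta P\,R_{-p}.
$$
Its inverse is $D_{p,-\eta}$. A \emph{chain of length $r$} is a line map $C=R_1D_r\cdots D_1$, where the $D_i$ are dipoles. For a sequence of positive integers $\br=(r_1,\dots,r_s)$, let $\cH(\br)$ be the set of all maps $H_s\cdots H_1$, where $H_i$ is any horn map of any chain of length $r_i$. For a circle map $E$ define
$$
\nu_\br(E)=\sup\{\nu(HE)\mid H\in\cH(\br)\}.
$$
This number does not change if $E$ is composed with translations on either side. Since $D_{p,0}=\id$, we also have $\nu_\br(E)\ge\nu(R_aE)$ for all $a$.

The first theorem relates these maps to rational maps.

\begin{TA}
For every $\br$ there is an integer $d_0$ such that, for all $H\in\cH(\br)$,
$$
\nu(H)\le\sup\nu(A^{-1}B),
$$
where $A$ and $B$ range over the rational circle maps of degree at most $d_0$.
\end{TA}

To state the second theorem, write a chain $C$ of length $r$ as a composition of translations and $2r$ factors $P^{\pm1}$. An orbit of $C$ \emph{meets} such a factor when it enters this factor at the point $0$. Each factor is met by exactly one orbit, and only once. Suppose that the same orbit meets all of them, in the order $P^{\epsilon_1},\dots,P^{\epsilon_{2r}}$. For nearby values of the parameters of the dipoles, follow the point which leaves the $i$-th of these factors at $0$ through the same sequence of maps as before. Let $\Omega_i$ be the point at which it enters the $(i+1)$-st factor. Then $\Omega_1,\dots,\Omega_{2r-1}$ are analytic functions of the parameters, and they vanish at $C$.

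\begin{definition}
Such a chain is \emph{special} if the differentials $d\Omega_1,\dots,d\Omega_{2r-1}$ are linearly independent and $\epsilon_{2i}=-\epsilon_{2i-1}$ for $1\le i\le r$. The $i$-th pair of factors is \emph{positive} if $\epsilon_{2i-1}=1$, and \emph{negative} otherwise. The \emph{special horn map} of $C$ is the one for which $\Phi_+$ and $\Phi_-$ vanish at a common point of the distinguished orbit.
\end{definition}

A special horn map $H$ fixes $0$ and is an analytic diffeomorphism of $(0,1)$. The limits (\ref{std}) are holomorphic in far right and far left half-planes respectively, and depend analytically on the parameters. Hence $H$ and the nearby horn maps have, near $0$, the form
\begin{equation}\label{fact}
\gamma_{2r}P^{\epsilon_{2r}}\gamma_{2r-1}\cdots\gamma_1P^{\epsilon_1}\gamma_0.
\end{equation}
Here the $\gamma_i$ are real and holomorphic in a fixed disk about $0$, have positive derivative at $0$, and depend analytically on the parameters. We have $\gamma_i(0)=\Omega_i$ for $0<i<2r$, while $\gamma_0(0)$ and $\gamma_{2r}(0)$ can be adjusted through the additive constants in $\Phi_\pm$. For $H$ itself all the $\gamma_i$ fix $0$. If $g$ is an analytic local diffeomorphism fixing $0$, then so is $P^{-1}gP$. It follows that $P^{-1}HP$ is analytic at $0$. If all the pairs are positive, $H$ is an analytic diffeomorphism of $\R$.

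\begin{TB}
Let $H\in\cH(\br)$ be a composition of special horn maps of chains of lengths $r_1,\dots,r_s$. Suppose that the total number of negative pairs is nonzero and is the sum of some of the $r_i$. Let $F$ be an analytic circle diffeomorphism such that $F(0)=0$ and $F'-1$ changes sign at $0$. If $T=\bar HF$ is parabolic and $E$ is a horn map of $T$, then
$$
\nu_\br(E)\le\nu_\br(\bar F).
$$
\end{TB}

The point of Theorem B is that the same $\br$ appears on both sides.

\section{Proof of the Main Theorem assuming Theorems A and B}

\subsection{Two special chains}

\begin{lemma}\label{H0}
The map $C_0=R_1D_{0,-1/8}$ is a special chain whose only pair is positive. Its special horn map $H_0$ satisfies $H_0<\id$ on $(0,1)$.
\end{lemma}

\begin{proof}
Put $\varphi(x)=(x^3-1)^{1/3}$ and $U(x)=2C_0(x/2)=\varphi(x)+2$. The maximum of $x-\varphi(x)$ is $2^{2/3}<2$, so $C_0$ is a chain. The orbit $0\mapsto1/2\mapsto1$ of $C_0$ meets first $P$ and then $P^{-1}$. For $R_1D_{0,\eta}$ we have $\Omega_1=(\eta^{1/3}+1)^3+\eta$, whose derivative at $\eta=-1/8$ is $2$. So $C_0$ is special.

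Let $\Phi=\lim_{j\to+\infty}(U^j-2j)$. The reflection $x\mapsto2-x$ conjugates $U$ to $U^{-1}$, so the corresponding limit as $j\to-\infty$ is $2-\Phi(2-x)$. Let $s_0=1-2^{-1/3}$. Then $U(1-s_0)=1+s_0$, and the distinguished orbit of $U$ passes through $1$. We therefore have to prove
\begin{equation}\label{goal}
\Phi(1+s)+\Phi(1-s)<2\Phi(1),\qquad 0<s\le s_0.
\end{equation}
Write $U(1-s)=2-u$ and $U(1+s)=2+v$, so that $0<u\le2^{-1/3}$. The map $U$ is increasing and concave on $(1,\infty)$ and sends this interval into itself. Hence $\Phi$ is concave there. Since $U(1)=2$, the inequality (\ref{goal}) will follow from
\begin{equation}\label{goal2}
\varphi(2+v)+\varphi(2-u)<2\varphi(2).
\end{equation}

We have $v^3-u^3=6s^2$. Also $s\le2s_0u^3$, because $u^3/s=3-3s+s^2$ decreases. Thus $0<v-u\le2s^2/u^2\le8s_0^2u^4$, and
$$
\varphi(2+v)-\varphi(2+u)\le 8s_0^2\,\varphi'(2)\,u^4<\tfrac38u^4,
$$
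as $8s_0^2<0.341$ and $\varphi'(2)=(8/7)^{2/3}<1.094$. It remains to see that
$$
W(u):=\frac{2\varphi(2)-\varphi(2+u)-\varphi(2-u)}{u^2}\ge\tfrac38u^2 .
$$
For $x>1$ we have $x-\varphi(x)=\sum_{j\ge1}c_jx^{1-3j}$ with all $c_j>0$. So $W$ is a power series in $u^2$ with positive coefficients, and it increases on $[0,1)$. Direct evaluation gives
\begin{gather*}
W(0)>0.156>\tfrac38(0.64)^2,\qquad W(0.64)>0.209>\tfrac38(0.74)^2,\\
W(0.74)>0.238>\tfrac38\,2^{-2/3}.
\end{gather*}
These three inequalities cover $[0,2^{-1/3}]$, and (\ref{goal2}) follows.
\end{proof}

\begin{lemma}\label{H1}
There is a special chain of length $3$, with exactly one negative pair, whose special horn map satisfies
$$
H_1(x)=\lambda x-c|x|^{4/3}+O(|x|^{5/3}),\qquad\lambda,c>0.
$$
The map $H_1^*=\bar H_1^{-1}$ is also the special horn map of such a chain.
\end{lemma}

\begin{proof}
For a large integer $L$ consider
$$
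C=R_1\,D_{L+\tilde p,\tilde\kappa}\,D_{0,\eta}\,D_{L+p,\kappa}.
$$
We number the dipoles in the order in which they act. Let
$$
\zeta(\eta)=\lim_{j\to\infty}\big((R_1D_{0,\eta})^j(1)-1-j\big).
$$
Let the five parameters vary in a small complex neighborhood of the point
\begin{equation}\label{pt}
\eta=-1/8,\qquad p=\tilde p=\zeta(-1/8),\qquad\kappa=-1,\qquad\tilde\kappa=1.
\end{equation}
We look for an orbit $x_j=C^j(x_0)$ with the following itinerary. At $x_0\approx0$ it meets the factor $P$ of the second dipole, and at $x_1\approx1/2$ the factor $P^{-1}$ of the second dipole. At $x_{L+1}=L+p$ it meets $P$ in the first dipole and then $P^{-1}$ in the third. At $x_{L+2}\approx L+p+1$ it meets $P^{-1}$ in the first dipole and then $P$ in the third.

This itinerary defines holomorphic functions $\Omega_1,\dots,\Omega_5$ of the parameters. A dipole moves a point at distance $\rho$ from its center by $O(\rho^{-2})$. Hence, as $L\to\infty$, we have uniformly
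\begin{align*}
\Omega_1&\to(\eta^{1/3}+1)^3+\eta,&\Omega_3&\to(p+\kappa^{1/3}-\tilde p)^3+\tilde\kappa,\\
\Omega_4&\to(\tilde p+1-p)^3+\kappa,&\Omega_5&\to p-\tilde p.
\end{align*}
The function $\Omega_2$ converges uniformly as well. Indeed, for fixed $J$ the first $J$ and the last $J$ steps of its itinerary converge, and in the remaining steps the dipoles contribute $O(1/J)$ in total. On the locus $\tilde p=p$, $\tilde\kappa=-\kappa$, the first and third dipoles cancel in the limit, and the limit of $\Omega_2$ is $\zeta(\eta)-p$.

In the limit, the equations $\Omega_5=\Omega_3=0$ cut out this locus transversally. On it, $\Omega_4$, $\Omega_1$ and $\Omega_2$ determine $\kappa$, $\eta$ and $p$ in turn, each with a nonzero derivative. So (\ref{pt}) is a nondegenerate zero of the limit system. For large $L$ the system $\Omega_1=\dots=\Omega_5=0$ therefore has a unique zero near (\ref{pt}). This zero is nondegenerate, tends to (\ref{pt}), and is real by uniqueness. For these parameters $C-C_0\to0$ uniformly on $\R$, so $C>\id$. Thus $C$ is a special chain, and only its last pair is negative.

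In (\ref{fact}), the germ between the two factors of that pair is
$$
\gamma_5(x)=D_{0,\eta}(x+L+p)-L-\tilde p.
$$
Since $D_{0,\eta}''(x)=2\eta x(x^3+\eta)^{-5/3}$, we have $\gamma_5''(0)<0$. So $P\gamma_5P^{-1}$ has an expansion of the asserted form. The parts of (\ref{fact}) before and after it are analytic, and the expansion of $H_1$ follows.

Finally, $\bar D_{p,\eta}^{-1}=D_{-p,\eta}$. Hence $\bar C^{-1}$ is conjugate by a translation to a chain of length $3$. Reversing time preserves the sign of each pair and multiplies each $\Omega_i$ by a nonvanishing analytic function. So this chain is special, and its special horn map is $H_1^*$.
\end{proof}

\subsection{The horn map of $M^nF$}

Call an analytic circle diffeomorphism $F$ \emph{$n$-admissible} if $F(0)=0$, $F'(0)=1$ and $|\cN F|\le n^2$ on $[-n^{-2},n^{-2}]$. No bound is imposed outside this interval.

\begin{lemma}\label{horn}
Let $M$ be a parabolic circle map with Fatou coordinates $Z_\pm$ and horn map $\chi=Z_+Z_-^{-1}$, and let $\rho>0$. For all large $n$ and every $n$-admissible $F$, the map $M^nF$ is parabolic and has a horn map $E$ with the following properties.
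\begin{itemize}
\item[1.] There are analytic maps $\psi_\pm$ on $[-3n/4,3n/4]$ with $\psi_\pm-\id=O(1)$, $\log\psi_\pm'=O(1/n)$ and $\cN\psi_\pm=O(n^{-2})$, such that
$$
nE(z/n)=\psi_+Z_+FZ_-^{-1}\psi_-^{-1}(z),\qquad|z|\le2n/3.
$$
\item[2.] $E-\id=O(n^{-1/3})$.
\item[3.] For $\rho\le|u|\le2/3$ we have $\cN E(u)=O(n)$ and
$$
\log E'(u)=\log\chi'(\omega(u))+O(1/n),
$$
where $\omega$ is continuous and $\omega(u)=nu+O(1)$.
\end{itemize}
The threshold for $n$ and the constants depend only on $M$, $Z_\pm$ and $\rho$.
\end{lemma}

\begin{proof}
Let $Z$ stand for $Z_-$ near $0$ or $Z_+$ near $1$, and measure $x$ from that endpoint. The expansion of the Fatou coordinate and Cauchy's estimates give
$$
|Z|\asymp|x|^{-1/3},\quad Z'\asymp|x|^{-4/3},\quad\cN Z=O(|x|^{-1}),\quad(\cN Z)'=O(x^{-2}).
$$
For $|x|\le n^{-2}$ we have $\log F'=O(n^2|x|)$ and $F(x)-x=O(n^2x^2)$. Put $e_\pm=Z_\pm FZ_\pm^{-1}$. When $n^2|x|$ is small,
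$$
\cN e_\pm(Z(x))\,Z'(x)=\cN F(x)+\cN Z(F(x))\,F'(x)-\cN Z(x)=O(n^2).
$$
Estimating $Z(F(x))-Z(x)$ and $\log(Z'(F(x))F'(x)/Z'(x))$ in the same way, we find a constant $K$ such that, for $\pm z\ge Kn^{2/3}$,
\begin{equation}\label{e}
e_\pm(z)-z=O\Big(\frac{n^2}{z^2}\Big),\quad\log e_\pm'(z)=O\Big(\frac{n^2}{|z|^3}\Big),\quad\cN e_\pm(z)=O\Big(\frac{n^2}{z^4}\Big).
\end{equation}
After increasing $K$, the same bounds hold for $e_\pm^{-1}$. Now $\chi-\id$ is bounded, and
\begin{equation}\label{mid}
Z_+FZ_-^{-1}=\chi e_-=e_+\chi .
\end{equation}
By (\ref{e}) this map is $\id+O(n^{2/3})$ for $|z|\ge2Kn^{2/3}$, and by monotonicity it is so on all of $\R$. Hence $e_+=\id+O(n^{2/3})$ on $\R$. In the coordinate $Z_+$ the map $M^nF$ is $R_ne_+$, so $M^nF>\id$ on $(0,1)$. Since $P^{-1}FP(w)=w+O(w^4)$, the map $M^nF$ is parabolic.

For $|z|\le3n/4$ define
$$
\psi_+(z)=\lim_{j\to\infty}\big((e_+R_n)^j(z)-jn\big),\qquad
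\psi_-(z)=\lim_{j\to\infty}\big((e_-^{-1}R_{-n})^j(z)+jn\big).
$$
By induction from (\ref{e}), the $j$-th factor $e_+$ or $e_-^{-1}$ is evaluated at a point of modulus at least $jn/5$. Summing (\ref{e}) over $j$ gives the convergence and the three bounds on $\psi_\pm$. By (\ref{aff}), the maps $n^{-1}\psi_+Z_+F$ and $n^{-1}\psi_-Z_-$ are restrictions of Fatou coordinates of $M^nF$. This proves the first assertion, and the second follows from the bound on (\ref{mid}). For the third, use the form $\chi e_-$ of (\ref{mid}) when $u<0$ and the form $e_+\chi$ when $u>0$. Let $\omega(u)$ be the point at which $\chi$ is evaluated, and apply (\ref{e}) with $|z|\asymp n$.
\end{proof}

\begin{lemma}\label{M}
There is a parabolic circle map $M$, whose horn map is not a translation, such that $\bar M$ is a composition of $H_1$, $H_1^*$ and some copies of $H_0$.
\end{lemma}

\begin{proof}
Let $M_0=\bar H_0$. By Lemma~\ref{H0} it is an analytic circle diffeomorphism with $M_0(0)=0$ and $M_0>\id$ on $(0,1)$. In particular $M_0'(0)=1$. Let $Q=\overline{H_1^*H_1}$. By Lemma~\ref{H1},
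$$
Q(x)=x+c'|x|^{4/3}+O(|x|^{5/3}),\qquad c'>0.
$$
Choose a small $\delta>0$ with $Q(x)>x$ for $0<|x|\le\delta$, and then $l$ with $M_0^lQ(\delta)>1-\delta$. Then $M_1=M_0^lQ$ exceeds the identity on $(0,1)$, so it is parabolic.

Apply Lemma~\ref{horn} to $M_1$ and $F=M_0$, which is $n$-admissible for all large $n$. Suppose that the horn maps of $M_1$ and of all these maps $M_1^nM_0$ are translations. Letting $n\to\infty$ in the first assertion, we see that $Z_+M_0Z_-^{-1}$ has derivative $1$. By (\ref{mid}), $e_-$ is a translation, and by (\ref{e}) it is the identity. This contradicts $M_0\ne\id$. So either $M_1$ or one of the maps $M_1^nM_0$ can be taken as $M$.
\end{proof}

\subsection{Creating many cycles}

Fix $M$ as in Lemma~\ref{M}, with Fatou coordinates $Z_\pm$ and horn map $\chi$. Let $n$ be a multiple of $3$, and let $\br$ be the sequence of lengths of the chains in $H=\bar M^n$. There are $2n$ negative pairs, and $2n$ of the $r_i$ are equal to $3$. So $H$ satisfies the hypothesis of Theorem B.

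\begin{proposition}\label{inf}
If $n$ is large enough, then $\nu_\br(H_0)=\infty$.
\end{proposition}

\begin{proof}
Since $\chi$ is not a translation, there are $x_1,x_2\in(0,1)$ at which $Z_+'/Z_-'=\chi'\circ Z_-$ takes values $\lambda_1>1$ and $\lambda_2<1$. Choose $\rho>0$ with $x_1,x_2\in[4\rho,1-4\rho]$. All the constants below are independent of $n$, of $k$, and of the choices made.

We define $n$-admissible maps $F_k$ such that $F_k'-1$ changes sign at $0$. Start with $F_0=\bar H_0$, which has this property because the analytic function $F_0-\id$ has a strict minimum at $0$. Given $F_k$, let $E_k$ be the horn map of $M^nF_k$ provided by Lemma~\ref{horn}. It is an analytic circle diffeomorphism. Choose $i(k)\in\{1,2\}$ freely. The periodic function $\log\chi'$ takes both signs. So, by the third assertion of Lemma~\ref{horn} and the periodicity of $E_k'$, there is a point $\theta_k=x_{i(k)}+O(1/n)$ at which $E_k'-1$ changes sign. Put
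$$
F_{k+1}(x)=E_k(\theta_k)-E_k(\theta_k-x).
$$
Since $\cN E_k=O(n)$ on $[\rho,1-\rho]$, this map is $n$-admissible when $n$ is large. The map $\bar F_{k+1}$ differs from $E_k$ by translations. Hence Theorem B gives
\begin{equation}\label{mono}
\nu_\br(H_0)\ge\nu_\br(E_0)\ge\nu_\br(E_1)\ge\cdots.
\end{equation}

Let $\psi_\pm$ be the maps which Lemma~\ref{horn} associates with $F_{k+1}$. On $[-2\rho,2\rho]$ define
$$
\beta_k(u)=\tfrac1n\,\psi_-Z_-(\theta_k-u),\qquad\alpha_k(v)=\tfrac1n\,\psi_+Z_+(E_k(\theta_k)-v).
$$
As $E_k-\id=O(n^{-1/3})$, the arguments of $Z_\pm$ lie in $[\rho,1-\rho]$. So $\alpha_k$ and $\beta_k$ are decreasing, their values and derivatives are $O(1/n)$, and $\cN\alpha_k$ and $\cN\beta_k$ are $O(1)$. The first assertion of Lemma~\ref{horn} says that
\begin{equation}\label{copy}
E_{k+1}\beta_k=\alpha_kE_k\quad\text{on }[-\rho,\rho].
\end{equation}
Let $u_0=0$, $u_{k+1}=\beta_k(u_k)$, $v_k=E_k(u_k)$ and $\sigma_k=\log E_k'(u_k)$. Then $u_k=O(1/n)$ and $v_k=O(n^{-1/3})$. By (\ref{copy}),
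\begin{equation}\label{walk}
\sigma_{k+1}-\sigma_k=\log\frac{\alpha_k'(v_k)}{\beta_k'(u_k)}=\log\lambda_{i(k)}+O(n^{-1/3}).
\end{equation}

For $0\le k<J$ put
$$
y_k=\beta_{J-1}\cdots\beta_k\big((-1)^{J-k}\rho\big).
$$
The maps $\beta_j$ are decreasing and take values of size $O(1/n)$. Therefore
$$
u_J<y_0<y_1<\dots<y_{J-1}<u_J+1.
$$
The chord of $E_k$ over the interval between $u_k$ and $\pm\rho$ has slope $1+O(n^{-1/3})$. The maps $\alpha_j$ and $\beta_j$ are uniform contractions with bounded $\cN$, so their compositions have uniformly bounded distortion. Hence (\ref{copy}) yields
\begin{equation}\label{chord}
\log\frac{E_J(y_k)-v_J}{y_k-u_J}=\sigma_J-\sigma_k+O(1),
\end{equation}
uniformly in $k$ and $J$.

Now fix $n$ large. By (\ref{walk}), the sign of $\sigma_{k+1}-\sigma_k$ is at our disposal, and its modulus lies between two positive constants. Let $\Lambda$ be a large constant and let $\ell\ge1$. Choose the $i(k)$ so that $\sigma_k$ is alternately above $\Lambda$ and below $-\Lambda$ at $\ell+1$ successive moments, and stop at a later moment $J$ at which $\sigma_J=O(1)$. By (\ref{chord}), the corresponding chords of $E_J$ have slopes alternately smaller and larger than $1$. So for $G=R_{u_J-v_J}E_J$, the function $G-\id$ alternates in sign at $\ell+1$ of the points $y_k$. Using the basis $(G,R_1)$, we get $\nu_\br(E_J)\ge\nu(G)\ge\ell$. The proposition follows from (\ref{mono}).
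\end{proof}

For a real trigonometric polynomial $q$ of period $1$, put
$$
\langle q\rangle=\tfrac1\pi\arctan(\pi q),\qquad\text{so that}\qquad e^{2\pi i\langle q\rangle}=\frac{1+i\pi q}{1-i\pi q}.
$$
Adding $\langle q\rangle$ to a rational circle map gives, if the sum is increasing, a rational circle map whose degree is larger by at most $2\deg q$.

\begin{proof}[Proof of the Main Theorem]
The maps $HH_0$ with $H\in\cH(\br)$ belong to $\cH(1,r_1,\dots,r_s)$. By Proposition~\ref{inf} and Theorem A, there is $d_0$ such that for every $N$ some rational circle maps $A$ and $B$ of degree at most $d_0$ satisfy $\nu(A^{-1}B)\ge2N$. This inequality persists under small perturbations.

If $A$ has critical points $a_i$ on $\R/\Z$, there are at most $2d_0$ of them. Let $q$ be a primitive of $1-c\prod_i(1-\cos2\pi(x-a_i))$, where $c$ makes the mean of this function zero. Then $A+\langle\varepsilon q\rangle$ is a diffeomorphism for small $\varepsilon>0$. Treating $B$ in the same way, we may assume that $A$ and $B$ are diffeomorphisms of degree at most $d=5d_0$.

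Let $f_\varepsilon=A^{-1}R_\varepsilon B$. Let $(g_\varepsilon,h_\varepsilon)$ and $x_0<\dots<x_{2N}$ be as in the definition of $\nu$, for all small $\varepsilon$. Here $g_\varepsilon=f_\varepsilon^iR_j$ with fixed $i\ne0$ and $j$, so $\partial g_\varepsilon/\partial\varepsilon$ does not vanish. By Sard's theorem we can choose $\varepsilon$ so that all the fixed points of $g_\varepsilon$ are hyperbolic. Then $(x_0,x_{2N})$ contains at least $N$ attracting and $N$ repelling fixed points of $g_\varepsilon$. They lie in one fundamental domain of $h_\varepsilon$, so they belong to distinct cycles of $f_\varepsilon$ on the circle. Whatever the sign of $i$, at least $N$ of these cycles are attracting.
\end{proof}

\section{Proof of Theorems A and B}

\subsection{Passing near the singularities}

We use the classical distortion bound. If $T>\id$ is a $C^2$ diffeomorphism on the intervals $I=[x,T(x)],\,T(I),\dots,T^{j-1}(I)$, then the oscillation of $\log(T^j)'$ on $I$ is at most the integral of $|\cN T|$ over their union.

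Fix odd numbers $m_0,\dots,m_l$. For $t\to0^+$ consider maps defined near $0$ by
\begin{equation}\label{Tt}
T_t=g_{l+1}\,S_{m_l}(\xi_l)\,g_l\cdots g_1\,S_{m_0}(\xi_0)\,g_0,
\end{equation}
where $g_i$ and $\xi_i$ depend on $t$. We assume that the $g_i$ are real and holomorphic in a fixed disk, fix $0$, and converge uniformly to maps with positive derivative at $0$. Put $c_i=\lim(g_i\cdots g_0)'(0)$. We also assume that $c_{l+1}=1$, that $\xi_i/(c_it)^{m_i}\to\eta_i$, and that
\begin{equation}\label{V}
V=S_{m_l}(\eta_l)\cdots S_{m_0}(\eta_0)
\end{equation}
is a line map. Let $H_V$ be its horn map normalized by $\Phi_\pm(0)=0$, and let $\Gamma_t=g_{l+1}\cdots g_0$.

\begin{lemma}\label{pass}
There are $K,\delta_0>0$ such that the following hold.
\begin{itemize}
\item[1.] $t^{-1}T_t(tw)\to V(w)$ locally uniformly on $\R$.
\item[2.] Uniformly for $Kt\le|w|\le\delta_0$,
$$
T_t(w)=\Gamma_t(w)+t\big(1+O(|w|+t^2/w^2)+o(1)\big),\qquad\cN T_t(w)=O(1+t/w^2).
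$$
\item[3.] Suppose that $T_t>\id$ on a fixed neighborhood of $0$, and put $w_j=T_t^j(0)$. For every $\varepsilon>0$ there is $\delta>0$ with the following property. If $i,j\to\infty$ as $t\to0$, and $w_{-i},\dots,w_{j+1}$ lie in $[-\delta,\delta]$, then for small $t$ the map
$$
T_t^{i+j}:[w_{-i},w_{-i+1}]\to[w_j,w_{j+1}],
$$
rescaled affinely to a self-map of $[0,1]$, is $\varepsilon$-close to $H_V$.
\end{itemize}
\end{lemma}

\begin{proof}
After rescaling by $t$ the maps $g_i$ become linear in the limit. This gives the first assertion.

For complex $w$ with $Kt/2\le|w|\le2\delta_0$, all the factors of (\ref{Tt}) are holomorphic. A factor $S_{m_i}(\xi_i)$ with $m_i\ge3$ moves its argument by $O(t^3/|w|^2)$. A factor with $m_i=1$ moves it by $c_it(\eta_i+o(1))$, and the later maps $g_j$ multiply this amount by $c_i^{-1}(1+O(|w|)+o(1))$. The $\eta_i$ with $m_i=1$ add up to $1$, since $V$ is a line map. This gives the formula for $T_t$. In particular $T_t-\Gamma_t=O(t)$, and Cauchy's estimates give the bound on $\cN T_t$ when $K$ is large.

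For the third assertion take $J$ large, and cut the orbit at the times $\pm J$. By the first assertion, the middle part converges to the rescaling of
$$
V^{2J}:[V^{-J}(0),V^{-J+1}(0)]\to[V^J(0),V^{J+1}(0)].
$$
By (\ref{aff}) this tends to $H_V$ as $J\to\infty$. By the second assertion, the two outer parts have distortion $O(\delta+1/J)$.
\end{proof}

\subsection{Separating the dipoles}

\begin{lemma}\label{split}
Let $H\in\cH(\br)$ and $k=r_1+\dots+r_s$.
\begin{itemize}
\item[1.] $H$ is a limit of horn maps of chains of length $k$.
\item[2.] Let $l=2k$, let $m_i=3$ for even $i$, and let $m_i\in\{1,9\}$ for odd $i$. Suppose that the number $a$ of indices with $m_i=1$ is nonzero and is the sum of some of the $r_j$. Then $H$ is a limit of horn maps of line maps of the form \rm(\ref{V}).
\end{itemize}
\end{lemma}

\begin{proof}
In this proof $[C]$ denotes the horn map of a line map $C$ with the normalization (\ref{std}). Conjugating $C$ by a translation conjugates $[C]$ by the same translation. So the translations between the factors of $H$ can be absorbed into the chains. Up to translations on both sides, we may thus assume that $H=[C_s]\cdots[C_1]$, where $C_i$ is a chain of length $r_i$.

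Let $L\to\infty$ through the integers. Suppose that for each dipole $D$ of $C_i$ we have an increasing homeomorphism $\hat D$ of $\R$, depending on $L$, such that $\hat D-\id$ is holomorphic at infinity and
\begin{equation}\label{hat}
R_{-iL}\hat DR_{iL}\to D\ \text{ locally uniformly},\qquad
\hat D(x)-x=O\Big(\frac1{1+(x-iL)^2}\Big).
\end{equation}
Compose the $k$ maps $\hat D$ in any order which respects the order within each $C_i$, and then apply $R_1$. Call the result $V_L$. By (\ref{hat}),
$$
V_L(x)-x-1-\sum_i\big(C_i(x-iL)-(x-iL)-1\big)\to0
$$
uniformly on $\R$. So $V_L$ is a line map for large $L$. Along the orbit $x_j$ of $V_L$ with $\Phi_-(x_0)=u$, the quantity $x_j-j$ goes from $u$ to $[V_L](u)$. The steps at distance at least $J$ from all the points $iL$ change it by $O(1/J)$ in total, uniformly in $L$. Within distance $J$ of $iL$, the map $V_L$ converges to a translate of $C_i$ by an integer. Letting $L\to\infty$ and then $J\to\infty$, we obtain $[V_L]\to[C_s]\cdots[C_1]$. The choice $\hat D=R_{iL}DR_{-iL}$ proves the first assertion.

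We turn to the second. A cyclic permutation of the factors of (\ref{V}) is a conjugation by a map asymptotic to a translation, and does not change the set of horn maps. We may therefore regard (\ref{V}) as a product of $a$ blocks $S_3S_9S_3\cdots S_9S_3$, separated by arbitrary translations. The blocks contain $k-a$ factors $S_9$ in all. Note that $PS_3(\xi)P^{-1}=R_\xi$ and $PS_9(\xi)P^{-1}=S_3(\xi)$. So a block with $j\ge0$ factors $S_9$, conjugated by $R_p$, can be made equal to any map $D_{p,\eta}Y_j\cdots Y_1$, where each $Y_i$ has the form
\begin{equation}\label{Y}
Y=R_p\,P^{-1}R_{-D^\circ(0)}D^\circ P\,R_{-p}
\end{equation}
with an arbitrary dipole $D^\circ$. The translations between the blocks allow us to choose the $a$ centers $p$ freely, and to end with $R_1$.

Select some of the chains $C_i$ with total length $a$. Use the $a$ factors $D_{p,\eta}$ as the translates $R_{iL}DR_{-iL}$ of their dipoles. Use the factors $Y$ for the dipoles of the other chains. For each such factor, the center $p$ of its block is far from the place where it has to act. Taking $p$ as the origin, we must choose $Y$ so as to approximate $D_{z,\eta}$ in the sense of (\ref{hat}), where $\eta$ is fixed and $|z|\to\infty$.

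Take $D^\circ=D_{z^3,\,27z^6\eta}$ and put $\Delta=D^\circ-\id$, so that
$$
Y(x)=\big(x^3+\Delta(x^3)-\Delta(0)\big)^{1/3}.
$$
The substitution $y=z^3+3z^2s$ turns $D^\circ$ into $S_3(\eta)$. Since $|x^3-z^3|\ge\frac34z^2|x-z|$, we get
$$
\Delta(x^3)=O\Big(\frac{z^2}{1+(x-z)^2}\Big),\qquad\Delta(0)=O(1).
$$
The same substitution shows that $R_{-z}YR_z\to S_3(\eta)$ locally uniformly. For $|x|\le|z|/2$ we also have $\Delta(x^3)-\Delta(0)=O(|x|^3/|z|^3)$. Now apply the inequality $|(x^3+c)^{1/3}-x|\le4|c|/(3x^2)$, separately for $|x|\le|z|/2$ and for $|x|\ge|z|/2$. In both cases $Y(x)-x=O(1/(1+(x-z)^2))$. This is (\ref{hat}).
\end{proof}

\subsection{Proof of Theorem A}

By Lemmas~\ref{nu} and~\ref{split}, it suffices to treat the horn maps of chains of a fixed length $k$. We may assume $k\ge2$ by adding a trivial dipole. After a conjugation by a translation, such a chain is
$$
V=S_3(\eta_k)R_{\tau_k}\cdots S_3(\eta_1)R_{\tau_1},\qquad\tau_1+\dots+\tau_k=1.
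$$
Let $A$ be a lift of $z^{k+1}(1-cz^k)/(z^k-c)$, where $c=1/(2k+1)$. Then
$$
A'(x)=k+1-k\,\frac{1-c^2}{|e^{2\pi ikx}-c|^2}
$$
is positive except for double zeros at the points $j/k$. So $A$ is a rational circle map, and $A(j/k+x)-A(j/k)=\lambda\,\alpha(x)^3$, where $\lambda>0$ and $\alpha(x)=x+\cdots$ is analytic.

Choose real trigonometric polynomials $q_1$ of degree at most $2k$ and $q_2$ of degree less than $k$ such that, for $1\le j\le k$,
$$
q_1(j/k)=\lambda\eta_j,\qquad q_1'(j/k)=q_1''(j/k)=0,\qquad q_2((j-1)/k)=\tau_j.
$$
Then $\sum_{j=1}^kq_2(x+j/k)\equiv1$. For small $t>0$ put
$$
A_t=A+\langle t^3q_1\rangle,\qquad B_t=A_t\circ\big(R_{1/k}+\langle tq_2\rangle\big),\qquad f_t=A^{-1}B_t.
$$
Since $q_1'=O(A')$, the map $B_t$ is a rational circle map, and its degree is bounded in terms of $k$. Let $T_t=R_{-1}f_t^k$. The pair $(T_t,f_t^{-1})$ is a basis for $f_t$.

On compact sets disjoint from $\frac1k\Z$ we have $f_t=R_{1/k}+tq_2+O(t^2)$, and hence
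\begin{equation}\label{away}
T_t=\id+t+O(t^2),
\end{equation}
both in the $C^2$ norm. Near $j/k$ we can write $A_t(j/k+x)-A_t(j/k)=\lambda\,\alpha_t(x)^3$, with $\alpha_t=\alpha+O(t^3)$ holomorphic in a fixed disk. In the coordinate centered at $j/k$, therefore,
$$
A^{-1}A_t=\alpha^{-1}S_3(\xi)\,\alpha_t,\qquad\xi/t^3\to\eta_j.
$$
Thus $T_t$ has the form (\ref{Tt}) near $0$, with limit $V$ and with $\Gamma_t(w)-w=O(t|w|)$. By Lemma~\ref{pass} and (\ref{away}), $T_t>\id$ on a fundamental domain of $f_t$. As $T_t$ commutes with $f_t$, we have $T_t>\id$ on $\R$.

Let $x_*=-1/(2k)$ and $I_t=[x_*,T_t(x_*)]$. Let $\Theta_t$ be the conjugacy from $T_t$ to $R_1$ which is affine on $I_t$ and vanishes at $0$. Put $G_t=\Theta_tf_t^{-1}\Theta_t^{-1}$, so that $\nu(G_t)=\nu(f_t)$.

With $w_j=T_t^j(0)$, choose $i$ and $j$ such that $w_{-i}\in I_t$ and $w_j\in f_t(I_t)$. By (\ref{away}), the part of the orbit from $w_{-i}$ to $w_j$ which lies outside any fixed interval $[-\delta,\delta]$ contributes distortion $o(1)$. By Lemma~\ref{pass}, the rescaling of $T_t^{i+j}:[w_{-i},w_{-i+1}]\to[w_j,w_{j+1}]$ therefore tends to $H_V$. The map $\Theta_t$ on the first of these intervals, and the map $\Theta_tf_t^{-1}$ on the second, have distortion $o(1)$. Hence
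$$
G_t-G_t(0)\to H_V.
$$
The number $G_t(0)=\Theta_t(f_t^{-1}(0))$ depends continuously on $t$ and tends to $-\infty$. So for every $a$, the map $R_aH_V$ is a limit of maps $G_t$ modulo integer translations. Every horn map of $V$ is conjugate by a translation to some $R_aH_V$. Theorem A now follows from Lemma~\ref{nu}. \qed

\subsection{Proof of Theorem B}

Let $k=r_1+\dots+r_s$. We unfold $T$, choose the parameters so that the orbit of $0$ passes through two prescribed points, and then pass to the limit.

\medskip
\emph{Step 1: the unfolding.} For a special chain, the numbers $\gamma_i(0)$ in (\ref{fact}) have independent differentials. By the implicit function theorem they can be given arbitrary small values, with the horn map depending continuously on these values. Do this for every factor of $H$, keeping $\gamma_{2r}(0)=0$ in all the factors but the last, and then reflect. We obtain a continuous family $H_\xi\in\cH(\br)$, defined for small $\xi=(\xi_0,\dots,\xi_{2k})$ and equal to $H$ at $\xi=0$, such that near $0$
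$$
\bar H_\xi=R_{\xi_{2k}}h_{2k}\,P^{\epsilon_{2k}}\cdots R_{\xi_1}h_1\,P^{\epsilon_1}R_{\xi_0}h_0.
$$
The $h_i$ are holomorphic in a fixed disk, fix $0$ with positive derivative, and depend continuously on $\xi$. Put
$$
F_\theta(x)=F(x+\theta)-F(\theta),\qquad T_{\xi,\theta}=\bar H_\xi F_\theta.
$$
By Lemma~\ref{nu} and the definition of $\nu_\br$,
\begin{equation}\label{bound}
\nu(T_{\xi,\theta})\le\nu_\br(\bar F).
\end{equation}

Absorb $F_\theta$ into $h_0$. Let $m_i=3^{1+\epsilon_1+\dots+\epsilon_i}$ and $g_i(w)=h_i(w^{m_i})^{1/m_i}$. The $g_i$ are holomorphic near $0$, and
\begin{equation}\label{frame}
P^{-1}T_{\xi,\theta}P=S_{m_{2k}}(\xi_{2k})\,g_{2k}\cdots S_{m_0}(\xi_0)\,g_0.
\end{equation}
We have $m_i=3$ for even $i$. For odd $i$ we have $m_i=9$ in a positive pair and $m_i=1$ in a negative pair. So the $m_i$ satisfy the hypothesis of Lemma~\ref{split}.

The derivative of $\Gamma=g_{2k}\cdots g_0$ at $0$ equals $\mu(\xi)F'(\theta)^{1/3}$, where $\mu$ is continuous and $\mu(0)=1$. The analytic function $F'-1$ changes sign at $0$, so it is strictly monotone near $0$. Hence $\Gamma'(0)$ can be given any value near $1$, with $\theta$ depending continuously on this value and on $\xi$.

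\medskip
\emph{Step 2: the choice of parameters.} Fix a line map $V$ of the form (\ref{V}) with these $m_i$. Fix points $x_-\in(-1,0)$ and $x_+\in(0,1)$. Write $P^{-1}TP(w)=w+bw^2+\cdots$, and let $c_i$ be the value of $(g_i\cdots g_0)'(0)$ at $\xi=0$, $\theta=0$. For small $t>0$ and $|\sigma|\le\sqrt b$, let $T_{t,\sigma}$ denote the map $T_{\xi,\theta}$ determined by
$$
\xi_i=(c_it)^{m_i}\eta_i,\qquad\Gamma'(0)=1+\sigma\sqrt t.
$$
It depends continuously on $(t,\sigma)$ and tends to $T$ as $t\to0$. Lemma~\ref{pass} applies to (\ref{frame}), uniformly in $\sigma$, and
$$
\Gamma(w)-w=\sigma\sqrt t\,w+\big(b+O(|w|)+o(1)\big)w^2.
$$
Note that $|\sigma\sqrt t\,w|\le(t+bw^2)/2$. So the first two assertions of Lemma~\ref{pass} give $c,\delta_1>0$ such that, for small $t$,
\begin{equation}\label{low}
P^{-1}T_{t,\sigma}P(w)-w\ge c(t+w^2),\qquad|w|\le\delta_1.
\end{equation}
Since $T>\id$ on $(0,1)$, it follows that $T_{t,\sigma}>\id$ on $\R$.

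Interpolate the sequence $j\mapsto T_{t,\sigma}^j(0)$ linearly. Let $n_+$ and $-n_-$ be the real times at which it takes the values $x_+$ and $x_-$. They are continuous functions of $(t,\sigma)$. We claim that, uniformly in $\sigma$,
\begin{equation}\label{time}
\sqrt t\,n_\pm\to I_\pm(\sigma)=\int_0^\infty\frac{dv}{1\pm\sigma v+bv^2}.
\end{equation}
Indeed, put $v=w/\sqrt t$ and fix $\varepsilon>0$. On $\varepsilon\le|v|\le1/\varepsilon$, Lemma~\ref{pass} shows that our map is
$$
v\mapsto v+\sqrt t\,\big(1+\sigma v+bv^2+o(1)\big).
$$
So the number of steps in this range, multiplied by $\sqrt t$, tends to the corresponding part of the integral. By (\ref{low}), the number of the other steps is $O(\varepsilon/\sqrt t)+O(1)$. This proves (\ref{time}).

The difference $I_+-I_-$ has opposite signs at $\sigma=\pm\sqrt b$. Choose $0<\rho_1<\rho_2$ such that $\rho_1(I_++I_-)<2<\rho_2(I_++I_-)$ for all $\sigma$. For a large integer $\ell$, apply the Poincar\'e--Miranda theorem to the functions $n_+-n_-$ and $n_++n_--2\ell$ on the rectangle
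$$
|\sigma|\le\sqrt b,\qquad\rho_1\ell\le t^{-1/2}\le\rho_2\ell.
$$
We obtain $(t,\sigma)$ with $n_+=n_-=\ell$. Denote the corresponding map by $U_\ell$. Then
$$
U_\ell\to T,\qquad U_\ell^{\ell}(x_-)=0,\qquad U_\ell^{\ell}(0)=x_+.
$$

\medskip
\emph{Step 3: the limit.} Normalize the Fatou coordinates of $T$ by $\Phi_-(x_+)=0$ and $\Phi_+(x_-+1)=0$. We claim that
\begin{equation}\label{lav}
U_\ell^{2\ell}-\Phi_-^{-1}H_V\Phi_+R_1\to0\quad\text{uniformly on }[x_-,U_\ell(x_-)].
\end{equation}
Take $J$ large and write $U_\ell^{2\ell}=U_\ell^J\,U_\ell^{2\ell-2J}\,U_\ell^J$. On the two intermediate fundamental domains use the variable $w$, rescaled affinely to $[0,1]$. As $\ell\to\infty$, the first $J$ and the last $J$ iterates converge to iterates of $T$. By (\ref{aff}), in these coordinates their limits are as close as we wish to $\Phi_+R_1$ and to $\Phi_-^{-1}$ when $J$ is large. The middle part of the orbit stays in a neighborhood of $0$ which shrinks as $J\to\infty$. By the third assertion of Lemma~\ref{pass}, this part is as close as we wish to $H_V$. This proves (\ref{lav}).

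On $[x_+,U_\ell(x_+)]$ define $\Theta_\ell$ as the affine map onto $[x_+,T(x_+)]$ followed by $\Phi_-$. Extend it to $\R$ by $\Theta_\ell U_\ell=R_1\Theta_\ell$. Then $\Theta_\ell\to\Phi_-$ locally uniformly on $(0,1)$. By (\ref{lav}),
$$
\Theta_\ell\,U_\ell^{2\ell}R_{-1}\,\Theta_\ell^{-1}\to H_V\,\Phi_+\Phi_-^{-1}
$$
on an interval of length one, and hence on $\R$. The pair $(U_\ell,U_\ell^{2\ell}R_{-1})$ is a basis for $U_\ell$. So Lemma~\ref{nu} and (\ref{bound}) give
$$
\nu(H_V\Phi_+\Phi_-^{-1})\le\nu_\br(\bar F).
$$

As $x_\pm$ vary, $\Phi_+\Phi_-^{-1}$ runs through all the horn maps of $T$. Thus $\nu(\hat HE)\le\nu_\br(\bar F)$ for every horn map $\hat H$ of every line map of the form (\ref{V}) with our exponents $m_i$. By Lemmas~\ref{split} and~\ref{nu}, the same inequality holds for all $\hat H\in\cH(\br)$. This proves Theorem B, and with it the Main Theorem. \qed

\begin{thebibliography}{99}

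\bibitem{Ar1} V. I. Arnold, \emph{Remarks on the perturbation theory for problems of Mathieu type}, Uspekhi Mat. Nauk \textbf{38} (1983), no.~4, 189--203.

\bibitem{Ar2} V. I. Arnold, \emph{Arnold's Problems}, Springer, Berlin, and PHASIS, Moscow, 2004.

\bibitem{Do} A. Douady, \emph{Does a Julia set depend continuously on the polynomial?}, Complex Dynamical Systems, Proc. Sympos. Appl. Math. \textbf{49}, Amer. Math. Soc., 1994, 91--138.

\bibitem{Ko} O. Kozlovski, \emph{Cyclicity in families of circle maps}, arXiv:1303.4245.

\bibitem{La} P. Lavaurs, \emph{Syst\`emes dynamiques holomorphes: explosion de points p\'eriodiques paraboliques}, Th\`ese, Universit\'e Paris-Sud, Orsay, 1989.

\bibitem{NPT} S. Newhouse, J. Palis and F. Takens, \emph{Bifurcations and stability of families of diffeomorphisms}, Publ. Math. IH\'ES \textbf{57} (1983), 5--71.

\bibitem{OA} OpenAI, \emph{Uniform bounds for planar polynomial limit cycles}, preprint, 2026, github.com/openai/math.

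\bibitem{Shn} I. Shilin, \emph{Generic families of circle diffeomorphisms have many coexisting periodic orbits}, arXiv:2604.16125.

\bibitem{Sh} M. Shishikura, \emph{The Hausdorff dimension of the boundary of the Mandelbrot set and Julia sets}, Ann. of Math. (2) \textbf{147} (1998), 225--267.

\bibitem{Ya} M. V. Yakobson, \emph{Number of periodic trajectories for analytic diffeomorphisms of the circle}, Funct. Anal. Appl. \textbf{19} (1985), 79--80.

\end{thebibliography}

\end{document}
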